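\documentclass{amsart}

\usepackage{enumerate}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\sK}{{\mathcal{K}}}
\newcommand{\sM}{{\mathcal{M}}}
\newcommand{\sI}{{\mathcal{I}}}
\newcommand{\db}{\bar\partial}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\title[Closed Levi-flat hypersurfaces immersed in $\CP^2$]
{Closed Levi-flat hypersurfaces immersed in the complex projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A closed three-manifold is constructed, together with a Levi-flat immersion of
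class $C^{1,\gamma}$ into the complex projective plane. This shows that the
hypothesis on harmonic currents in Deroin's nonexistence theorem cannot be
removed. As a consequence, a closed embedded Levi-flat hypersurface is obtained
in an unramified domain over the projective plane. The immersion is built from
transverse conformal measures near a symmetric configuration of lines and
conics.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the question of whether a compact Levi-flat hypersurface in
the complex projective plane must have a singular point. We show that it need
not, if it is allowed to cross itself and is only required to be continuously
differentiable.

We begin with some terminology. A $C^1$ immersion of a three-manifold $M$ into
a complex surface is \emph{Levi-flat} if $M$ has a foliation, the \emph{Levi
foliation}, whose leaves are mapped to complex curves. It is \emph{of class
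$C^{1,\gamma}$} if $M$ is covered by foliation charts in which the immersion is
$C^{1,\gamma}$. The foliation is then of class $C^{1,\gamma}$ as well. A
manifold is \emph{closed} if it is compact and has no boundary.

Singular Levi-flat hypersurfaces are plentiful. Lebl \cite{lebl:nm} studied
their singular sets and the nowhere minimal CR submanifolds that they contain,
and in \cite{lebl:alg} he took up the global theory in $\CP^n$. The simplest
example is $\Im(z_1\bar z_2)=0$ in $\CP^2$, whose leaves are lines that all
meet at the singular point. Every algebraic example is singular, because its
leaves must meet. For further singular examples see Alkateeb and Rebelo
\cite{AR}.

For $n\geq 3$ there is no closed nonsingular Levi-flat hypersurface in $\CP^n$.
This is due to Lins Neto \cite{LN} in the real-analytic case and to Siu
\cite{Siu} in the smooth case; Cao and Shaw \cite{CS} treat Lipschitz
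hypersurfaces. The case $n=2$ is a long-standing problem, surveyed in
\cite{Sh}. The closest earlier work is that of Deroin \cite{Der}, who studied
the problem for immersions of class $C^1$. He proved that a closed
three-manifold has no Levi-flat $C^1$ immersion into $\CP^2$, provided that the
Levi foliation carries a harmonic current which is absolutely continuous, with
density bounded above and below. Our main result is that without this proviso
the statement is false.

\begin{thm}\label{main}
There exist $\gamma>0$, a closed three-manifold $M$, and a Levi-flat immersion
$M\to\CP^2$ of class $C^{1,\gamma}$.
\end{thm}

The immersion extends to a $C^1$ local diffeomorphism on a neighbourhood of the
zero section of its normal bundle. Pulling back the complex structure gives the
following.

\begin{cor}
There exists a complex surface with a locally biholomorphic map to $\CP^2$ that
contains a closed embedded Levi-flat hypersurface of class $C^{1,\gamma}$. In
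particular, such hypersurfaces exist in K\"ahler surfaces of constant positive
holomorphic sectional curvature.
\end{cor}

Thus the local geometry of $\CP^2$ along the hypersurface cannot by itself
exclude closed $C^1$ Levi-flat hypersurfaces. Our hypersurface does cross
itself, and $\gamma$ is small. We make no claim about embedded or smooth
Levi-flat hypersurfaces in $\CP^2$.

Let us describe the method. If $m$ is a measure on $\R$ with full support and no
atoms, then the graphs of the holomorphic functions
\begin{equation}\label{idea}
 w\longmapsto\int_0^\tau(\tau'-w)^{-2p}\,dm(\tau'),\qquad \Im w>0,
\end{equation}
form an immersed Levi-flat hypersurface. It is $C^1$ however singular $m$ may
be, because we can use $m$ to measure the transverse parameter. For $p=1$ and
Lebesgue measure the fibers are circles, as in the disc bundles of Diederich and
Ohsawa \cite{DO}. To fit \eqref{idea} into the normal bundle of a plane curve we
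need $p>1$, and $m$ must be a conformal density of dimension $p$ in the sense of
Patterson and Sullivan \cite{Pat,Sul}. Such a dimension is possible only after
twisting, as in Babillot and Ledrappier \cite{BL}.

Three obstructions then appear. The curves in the fibers must close up, their
direction must not spiral along the leaves, and the twisting must produce
exactly the dimension $p$. We work near a nodal curve, with $p=11/8$.
Holomorphic symmetries remove the first obstruction and an antiholomorphic
symmetry removes the second. The third is removed by choosing how far to open
the nodes. The pieces of $M$ are glued along tori in the manner of Handel and
Thurston \cite{HT}.

The paper is arranged as follows. In \S\ref{sec:nodal} we list the properties
of the nodal curve and set up coordinates. In \S\ref{sec:model} we define a
model foliation and derive the equation to be solved. The direction of the
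transverse derivative is found in \S\ref{sec:dbar}, and its length in
\S\ref{sec:meas}. In \S\ref{sec:int} we integrate it, and in \S\ref{sec:proof}
we prove Theorem \ref{main}. The nodal curve is constructed in
\S\ref{sec:ex}.

\section{Nodal curves and their collars}\label{sec:nodal}

Let $\Gamma$ be a compact connected nodal curve, with a holomorphic map to
$\CP^2$ that embeds a neighbourhood of each point. Different components
$\Gamma_i$ may have the same image. Let $\omega$ be the dualizing bundle of
$\Gamma$, let $K$ be the pullback of $K_{\CP^2}$, and put
$L=\omega\otimes K^{-1}$. On $\Gamma_i$, the sections of $L$ are the sections of
the normal bundle with at most simple poles at the nodes. If the branches at a
node are the axes of coordinates $(x,y)$, then $L$ is generated there by the
section that equals $x^{-1}\partial_y$ on the first axis and $y^{-1}\partial_x$
on the second. We write
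\[
 Q=z_1^2+z_2^2+z_3^2,\qquad
 J=z_1z_2z_3(z_1^2-z_2^2)(z_2^2-z_3^2)(z_3^2-z_1^2).
\]
The symbol $\asymp$ means equality up to bounded factors. The next proposition
is proved in \S\ref{sec:ex}.

\begin{prop}\label{config}
Let $s=2\pi/N$ with $N$ a large integer. There is such a curve $\Gamma$, mapped
equivariantly for a finite group $G$ of unitary and antiunitary transformations
of $\CP^2$, with the following properties.
\begin{enumerate}[(i)]
\item Every component is a line or a conic, and every node joins a line to a
conic. The holomorphic subgroup $G^+$ has index $2$, contains the stabilizers of
the components, and has $32$ orbits on the components.
\item The stabilizer of a line contains the reflection of order two in that
line. Each conic, with its nodes and its stabilizer, is unitarily equivalent to
$\{Q=0\}$, with the points $\{Q=J=0\}$ and the group of signed permutations. The
stabilizer of a node is nontrivial and acts faithfully on the fiber of $L$.
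\item Each line has ten nodes, lying on a circle. Their mutual distances are
$\asymp1$, except that on some lines five of them have mutual distances
$\asymp s$.
\item There is a $G$-invariant collection of nowhere zero holomorphic sections
$\sigma_i$ of $\omega^{-3}\otimes K^{-8}$ over the $\Gamma_i$. At each node the
quotient $\sigma_i/\sigma_j$ is positive and $\asymp s^{\pm3}$. If each edge of
the dual graph is directed from the larger section to the smaller, then the
quotient graph by $G$ is strongly connected.
\end{enumerate}
\end{prop}

\begin{lemma}\label{rigid}
On a conic of $\Gamma$, every invariant $L$-valued $(0,1)$-form is $\db$ of a
unique invariant section.
\end{lemma}

\begin{proof}
The degree of $L$ is positive, so a solution exists and can be averaged. An
invariant holomorphic section vanishes at the nodes by (ii). It is therefore a
section of the normal bundle, that is, an invariant quadratic form modulo $Q$.
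Hence it is zero.
\end{proof}

We now fix the parameters. Put
\[
 p=\tfrac{11}{8},\qquad \Lambda_0=s^{-3/14},\qquad
 \sI=[\Lambda_0(\log\Lambda_0)^{-A},\,\Lambda_0(\log\Lambda_0)^{A}].
\]
The constant $A$ is chosen in \S\ref{sec:proof}, and $s$ is then taken small.
For $\Lambda\in\sI$ let
\[
 \delta=e^{-\Lambda},\qquad \ell=2\pi^2/\Lambda .
\]
All constants are independent of $s$ and $\Lambda$, and $o(1)$ refers to
$s\to0$. We write $a\lesssim b$ if $a\leq(\log\Lambda)^Cb$, and $a\approx b$ if
$a\lesssim b\lesssim a$.

\begin{thm}[Mondello \cite{Mon}]
Attach a flat half-infinite cylinder to each boundary component of a compact
hyperbolic surface with $k$ geodesic boundary components. The resulting
punctured Riemann surface and the boundary lengths define a homeomorphism from
the Teichm\"uller space of bordered surfaces onto the product of the
Teichm\"uller space of punctured surfaces with $\R_+^k$.
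\end{thm}

So $\Gamma_i$ minus its nodes is the union of a hyperbolic surface $S_i$, with
all boundary lengths equal to $\ell$, and of cylinders. This decomposition is
$G$-invariant and continuous in $\Lambda$. Each cylinder is a punctured disc
$0<\abs x\leq\delta^{1/2}$. By the collar lemma the coordinate $x$ extends to
$\abs x\leq e^{-2\pi}$. With $h=-\log\abs x$, the metric on the \emph{half
collar} $2\pi\leq h\leq\Lambda/2$ is
\[
 \frac{\pi\abs{dx}}{\Lambda\abs x\sin(\pi h/\Lambda)} .
\]
The half collars are disjoint and have width $\log\Lambda+O(1)$. The rest of
$S_i$ is its \emph{thick part}.

\begin{lemma}\label{thick}
The thick part has diameter $O(\log\log\Lambda)$, and a fixed system of
generators of its fundamental group is represented by loops of that length. At a
node, the Fubini--Study length of $\partial_x$ is comparable to the distance $d$
to the nearest other node of the component.
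\end{lemma}

\begin{proof}
Let $r$ be this length. By Koebe's theorem $r=O(d)$, and the cylinder is a disc
of radius $O(r\delta^{1/2})$. By the Ahlfors--Schwarz lemma, on any domain in
$S_i$ our metric is at most the Poincar\'e metric of the domain. If $r/d$ were
small, the circle $h=4\pi$ would lie deep inside the annulus with radii
$Cr\delta^{1/2}$ and $d/C$, and so would be short. But its length is
$\asymp1$. Hence $r\asymp d$.

It follows that the thick part is covered by a bounded number of discs whose
doubles lie in $S_i$, together with one annulus of modulus $O(\log(1/s))$ if
there is a cluster of nodes. The discs have bounded diameter, and the annulus
can be crossed in length $O(\log\log(1/s))$.
\end{proof}

Away from the nodes, each component has an equivariant holomorphic tubular map
$\Psi_i$ from a neighbourhood of the zero section of $L$ to $\CP^2$. For a line
we use the projection from the point orthogonal to it. For $\{Q=0\}$ we use
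$(z,t)\mapsto[z+t(z_1^{-1},z_2^{-1},z_3^{-1})]$, where $t$ is homogeneous of
degree two. In both cases we normalize $\Psi_i$ to induce the identity on the
normal bundle.

At a node we always write $x$ for the collar coordinate on the line and $y$ for
the one on the conic. We extend them to coordinates on $\CP^2$ in which the
branches are the axes and the stabilizer acts diagonally. To do so, take fixed
coordinates with these two properties and reparametrize each one separately. All
choices are made continuously in $\Lambda$ at one node of each $G$-orbit, and are
then transported by $G$.

The section $\sigma_i$ is an isomorphism $\varpi_i\colon\omega^{11}\to L^8$.
Choose the frame $e$ of $L$ over the $x$-disc that equals $x^{-1}\partial_y$ at
the node, and for which $\varpi_i((dx/x)^{11})$ is a constant multiple of $e^8$.
Write $\kappa_i^8$ for the modulus of this constant, which depends on the node,
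and $\zeta$ for the fiber coordinate in the frame $e$. Do the same on the conic.
Then $\Lambda^{-C}\leq\kappa_i\leq\Lambda^C$, and
\begin{equation}\label{kappa}
 \kappa_i/\kappa_j\asymp s^{-3/8}=\Lambda_0^{7/4}
 \qquad\text{if the edge is directed from $i$ to $j$.}
\end{equation}
In these coordinates
\begin{equation}\label{chart}
 \Psi_i(x,\zeta)=(xe^{E_1},\,x^{-1}\zeta e^{E_2}),\qquad
 \abs{E_k}\leq\Lambda^C(\abs x+\abs\zeta\abs x^{-C}),
\end{equation}
as long as the last expression is small. The same holds on the conic, since the
poles of its tubular map have bounded order. Fix a small $c>0$ such that the
$E_k$ are $O(\delta^{c/2})$ for $\delta^{3c}\leq\abs x\leq 2\delta^c$ and
$\abs\zeta\leq\delta^{1/2}$.

\section{The model foliation}\label{sec:model}

Let $M_i$ be the set of pairs $(v,n)$, where $v$ is a unit tangent vector of
$S_i$ and $n$ is a ray in $L$ at the same point, such that $n^8$ is the ray of
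$\varpi_i(v^{-11})$. Here $v^{-1}$ is the dual covector. This is an eightfold
cover of the unit tangent bundle. Its fibers over $S_i$ are circles, which we
orient by the rotation of $v$. Foliate $M_i$ by requiring that, in the universal
cover of $S_i$, the vector $v$ point to a fixed ideal point $\tau$. If $W$ is an
upper half plane coordinate with $\tau=\infty$, then
\[
 u_0=\varpi_i\bigl((-i\,dW)^{11}\bigr)^{1/8}\in n
\]
is a holomorphic section of $L$ along the leaf. It is defined up to a positive
constant.

Over a half collar put $\eta=-i\pi\Lambda^{-1}\log x$, so that $e^\eta$ lies in
the upper half plane. The plaques with $\tau=0$ or $\infty$ are sixteen annuli,
which we call \emph{seams}. They separate sixteen \emph{blocks}. On a block we
have $\tau=-e^t$ or $\tau=e^t$, and we put $z=\eta-t$ or $z=t+i\pi-\eta$
respectively. Then $0<\Im z<\pi$, and $\Re z$ increases from $-\infty$ to
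$\infty$ along each fiber. In the frame $e$ we have, on the block $a$,
\begin{equation}\label{uzero}
 u_0=n_a\cosh(z/2)^{-2p},
\end{equation}
where $n_a$ is a constant of modulus one.

The points of $a$ over $\partial S_i$ at which $v$ is normal to $\partial S_i$
form a circle $\Sigma_a$. It is transverse to the leaves and is parametrized by
$t\in\R/\ell\mathbb Z$. We say that $a$ \emph{enters} or \emph{leaves} $M_i$
according to the direction of $v$ on $\Sigma_a$. This divides the blocks at a
node into two alternating \emph{families} of eight. Passing to the next block of
the same family multiplies $n_a$ by $e^{-2\pi ip}$.

At a node, any relation $xy=\delta e^{i\varphi}$ joins the two half collars
isometrically. Since $\sigma_i/\sigma_j>0$, it also matches the blocks on the
two sides, together with $n_a$ and $u_0$. We glue the block $a$ by
\begin{equation}\label{glue}
 xy=i\delta n_a ,
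\end{equation}
and denote the resulting space by $M^\flat$. The gluing jumps at the seams; this
will be repaired in \S\ref{sec:proof}. A leaf that contains no seam is called
\emph{regular}, and so are its points. All but countably many points of a fiber
are regular. A regular leaf is a complete hyperbolic surface. In its universal
cover, the lifts of the geodesics $\partial S_i$ are called \emph{walls}.
Distinct walls are at least $2\log\Lambda-O(1)$ apart.

The group $G^+$ acts naturally on $M^\flat$. We let an antiholomorphic
$\phi\in G$ act by $(v,n)\mapsto(\phi v,-\phi n)$. This preserves \eqref{glue},
and the sign compensates for the reversed orientation when we integrate along
fibers. By Proposition \ref{config}(ii), $G$ acts freely on the set of blocks.

\begin{lemma}\label{reach}
Let $q\in M_i$ be a regular point over the thick part, and let $b$ be a block
that enters $M_i$. Then a path of length $O(\log\log\Lambda)$ in the leaf of $q$,
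lying over the thick part, joins $q$ to a point of $b$ with $h=2\pi$ and
$\abs{\Re z}\leq1$.
\end{lemma}

\begin{proof}
The universal cover of $S_i$ is bounded by walls, each of which cuts off a gap
at infinity. Collapsing the gaps gives the circle action of a lattice with cusps.
Up to conjugacy this action does not depend on the parameters. The bundle $M_i$
determines one of its finitely many lifts to the eightfold cover of the circle.

Every orbit of the lifted action is dense. Indeed, let $\tau$ and $\tau'$ be less
than one turn apart. Take a hyperbolic element whose attracting point is near
$\tau'$ and whose repelling point is not between $\tau$ and $\tau'$. Its eighth
power acts on the cover with fixed points, so its iterates move $\tau$ close to
$\tau'$.

Along a wall, the entering blocks correspond to the eight arcs between
consecutive lifts of its gap. So there is an orbit with the following property:
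each of its points in the turn preceding $\tau$ gives a wall along which the leaf
$\tau$ lies in $b$. By density and compactness, two such walls can always be
found in a fixed finite list. By Lemma \ref{thick} we reach both half collars
within length $O(\log\log\Lambda)$.

If $\abs{\Re z}>1$ at the point reached, then the geodesic ray to $\tau$ runs
into that half collar for time $\log\Lambda-O(1)$. The ray from $q$ then lies in
this lift of the half collar at time $\frac12\log\Lambda$. That can happen for
only one of the two walls.
\end{proof}

Next we map the collars to $\CP^2$. Consider the annuli
\[
 Z=\{\delta^{1-c}\leq\abs x\leq\delta^c\},\qquad
 Z^+=\{\delta^{1-c/2}\leq\abs x\leq\delta^{c/2}\}.
\]
Both have bounded hyperbolic width. Let $\xi=\log x$. Let $\chi$ be a fixed
smooth function of $\Re\xi/\Lambda$ that equals $0$ for
$\abs x\geq\delta^{1/3}$ and $1$ for $\abs x\leq\delta^{2/3}$. For a block $a$,
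define $y$ by \eqref{glue}, write $\zeta=i\delta n_ae^Y$, and put
\[
 \Psi_a(x,Y)=(xe^{\chi Y},\,ye^{(1-\chi)Y}),\qquad
 x\in Z,\quad\abs Y\leq\Lambda^{1/3}.
\]
We modify this formula by the factors $e^{E_k}$ of \eqref{chart}, with the $E_k$
cut off inside $\abs x\geq\delta^{2c}$, and likewise at the other end. Then
$\Psi_a$ agrees with the two tubular maps near $\partial Z$. It is a local
diffeomorphism, holomorphic in $Y$. Replacing $n_a$ by $e^{i\varphi}n_a$ gives
the same map after the change of variables
\begin{equation}\label{twist}
 (\xi,Y)\longmapsto(\xi+i\varphi\chi,\,Y-i\varphi).
\end{equation}
This change preserves $\zeta$. It preserves $x$ at one end of $Z$ and $y$ at the
other.

The image of a graph $Y=Y(\xi)$ is a complex curve when the differentials of the
two coordinates have zero wedge product on it. Where the $E_k$ are absent, this
condition reads $(d\xi+Y\,d\chi)\wedge dY=0$. In general it is
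\begin{equation}\label{curve}
 \db\zeta=\mu\,\partial\zeta+\nu\zeta,\qquad
 \mu=\frac{Y\chi_{\bar\xi}}{1+Y\chi_\xi}+O(\delta^{c/4}),\quad
 \nu=O(\delta^{c/4}).
\end{equation}
The coefficients $\mu(\xi,Y)$ and $\nu(\xi,Y)$ are holomorphic in $Y$ and vanish
near $\partial Z$. The error bounds also hold for their derivatives. The
linearization of \eqref{curve} is
\begin{equation}\label{lin}
 \db u=\mu\,\partial u+(\mu_YY'+\nu_Y+\nu)u ,
\end{equation}
with $Y'=\partial Y$. Outside the annuli $Z$, both equations simply say that a
section of $L$ is holomorphic.

Until \S\ref{sec:proof} we treat $Y$ and $Y'$ as independent data. Put
$\alpha=1/10$. Choose one block from each $G$-orbit, at the chosen nodes. On the
parts of these blocks over $Z$, use the coordinates $\Lambda_0^{-1}\arg x$,
$\Lambda^{-1}\log\abs x$, and the angle of $v$, rescaled to run through $[0,1]$.
Let $\sK$ be the set of pairs $(Y,Y')$ there for which $Y$ and the coefficient
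of $d\xi/\Lambda$ in $Y'$ have $C^\alpha$ norm at most $\Lambda_0^{1/4}$. This
set is convex, compact in the uniform topology, and independent of $\Lambda$. We
extend each pair to all blocks by $G$. In the hyperbolic metric, the
coefficients of \eqref{lin} then have $C^\alpha$ norm $\lesssim\Lambda^{-3/4}$
on each block.

\section{The linearized equation along the leaves}\label{sec:dbar}

Let $q$ and $q'$ be regular points in a fiber of some $M_i$ that bound an arc of
angle $\vartheta\leq1$. They determine two ideal points in the universal cover
of the leaf of $q$. Let $d$ be the distance from $q$ to the nearest wall that
separates these points, and put
\[
 \rho(q,q')=\vartheta+e^{-d}.
\]
The second term allows for the jumps at the seams. With $\beta=\alpha/2$, define
\[
 \norm F_\rho=\sup\abs F+\sup\frac{\abs{F(q)-F(q')}}{\rho(q,q')^\beta}
\]
for functions on the regular leaves. When $\rho$ is below a small constant, the
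fibers identify the unit discs about $q$ and $q'$ in their leaves. We define
$\norm\cdot_*$ in the same way, using only such pairs, and using $C^\beta$ norms
on these discs in place of absolute values. By interpolation, the coefficients
of \eqref{lin} have $\norm\cdot_*\lesssim\Lambda^{-3/4}$. A real function is
called \emph{odd} if it is invariant under $G^+$ and changes sign under
$G\setminus G^+$.

\begin{prop}\label{linear}
For $\Lambda\in\sI$ and $(Y,Y')\in\sK$, equation \eqref{lin} has a unique solution
$u=u_0e^g$ along the regular leaves such that $\Re g$ is defined locally up to a
constant, $\theta=\Im g$ is single valued and odd, and
\[
 \norm\theta_\rho+\norm{dg}_*\leq\Lambda^{-1/2}.
\]
The form $dg$ is uniformly $C^\alpha$ along the leaves. At regular points,
$\theta$ and $dg$ depend continuously on the point and on $(\Lambda,Y,Y')$.
\end{prop}

The main step is the following lemma. The transverse contraction used at the
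start of its proof is in the spirit of Deroin and Kleptsyn \cite{DK}. We need a
bound that survives the pinching of the geodesics.

\begin{lemma}\label{poisson}
Let $F$ be odd, continuous along the leaves and supported over the annuli $Z^+$,
with $\norm F_\rho<\infty$. Then there is a unique odd $\theta$ with
$\norm\theta_\rho<\infty$ and $\Delta\theta=F$ along the regular leaves. It
satisfies $\norm\theta_\rho\lesssim\norm F_\rho$.
\end{lemma}

\begin{proof}
First let $\epsilon>0$, and let $\theta$ be a bounded solution of
$(\Delta-\epsilon)\theta=F$, with no condition on the support of $F$. We claim
that
\begin{equation}\label{holder}
 \norm\theta_\rho\leq C(\sup\abs\theta+\norm F_\rho),
\end{equation}
with $C$ independent of $\epsilon$.

Fix $q$ and $q'$, with ideal points $\tau$ and $\tau'$. Regard the visual angle
$\vartheta$ of the arc between them as a harmonic function on the hyperbolic
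plane. Remove from $\{\vartheta<1\}$ the walls that separate $\tau$ from $\tau'$,
and let $U$ be the component containing $q$. The separating walls are disjoint
and linearly ordered, so at most two of them are adjacent to $q$. Let $d_1,d_2$
be the distances to these. No wall that meets $U$ has an endpoint between $\tau$
and $\tau'$. Hence over $U$ the two leaves pass through the same blocks, and they
are identified by the fibers. Put
\[
 B=\vartheta^\beta+\sum_k(\cosh d_k)^{-\beta}.
\]
Then $B\asymp\rho^\beta$ on $U$, and $B\geq1/C$ on $\partial U$. We have
$\abs{\nabla\log\vartheta}\geq1/C$ on $U$, and
$\Delta(\cosh d_k)^{-\beta}\leq-\beta(1-\beta)(\cosh d_k)^{-\beta}$. Thus
$\Delta B\leq-B/C$. We compare the difference of the values of $\theta$ on the
two leaves with a multiple of $B$. The maximum principle for $\Delta-\epsilon$
then gives \eqref{holder}. If $\norm\theta_\rho<\infty$, then \eqref{holder} also
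holds for $\epsilon=0$: replace $F$ by $F-\epsilon\theta$ and let $\epsilon\to0$.

Now let $\theta$ be a solution as in the lemma. Put
$H=\sup\theta=\sup\abs\theta$ and $V=H-\theta\geq0$. Let $V_i$ be the infimum of
$V$ over the thick part of $S_i$. On each half collar let $T$ be the affine
function of $h$ that equals $0$ at $h=2\pi$ and $1$ on $\partial Z^+$. The
plaques over $\{0\leq T\leq1\}$ are conformally flat strips on which $V$ is
bounded and harmonic. Therefore
\begin{equation}\label{strip}
 V\geq(1-T)V_i .
\end{equation}
By Harnack's inequality, the values of $V+\norm F_\rho$ at points of a leaf a
bounded distance apart are comparable. The middle of a collar, between the two
levels $T=1/2$, has bounded width. Since $\inf V=0$, it follows from
\eqref{strip} that $V_i\leq C\norm F_\rho$ for some $i$.

Take any $i$, a block $b$ entering $M_i$, and a point $q$ over the thick part
where $V(q)\leq V_i+\epsilon$. Follow the path of Lemma \ref{reach}, and continue
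to the point $q_1$ with $h=2\pi+1$. By \eqref{strip}, the function
$V-V_i+CV_i/\Lambda$ is nonnegative and harmonic within distance one of this
path. Harnack's inequality gives
\[
 V(q_1)-(1-T(q_1))V_i\lesssim V_i/\Lambda+\epsilon .
\]
On the other hand, the segment $\{T=1,\ \abs{\Re z}\leq1\}$ has harmonic measure
at least $1/(C\Lambda)$ at $q_1$ in the strip. So the left side is at least
$1/(C\Lambda)$ times the minimum of $V$ on that segment. The segment is within
bounded distance of $\Sigma_b$. Letting $\epsilon\to0$, we obtain
\[
 \inf_{\Sigma_b}V\lesssim V_i+\norm F_\rho .
\]
By Harnack's inequality and \eqref{strip}, the same bound holds for $V_j$, where
$j$ is the component on the other side of $b$. The graph of $\Gamma/G^+$ is
connected and has $32$ vertices. Hence $\inf_{\Sigma_b}V\lesssim\norm F_\rho$ for
every block $b$.

Two regular points of $\Sigma_b$ are joined by a path of length at most $\ell$ in
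a leaf, followed by an arc of a fiber with $\rho=O(\ell)$. By \eqref{holder} and
the interior gradient estimate, the oscillation of $\theta$ on $\Sigma_b$ is at
most $C\ell^\beta(H+\norm F_\rho)$. Finally, $V(q)+V(\phi q)=2H$ when $\phi$ is
antiholomorphic. Taking $q\in\Sigma_b$ we get $H\lesssim\norm F_\rho$. This proves
the estimate and the uniqueness.

For existence let $\theta_\epsilon=(\Delta-\epsilon)^{-1}F$ on each leaf. These
functions are bounded and odd. If their suprema stay bounded as $\epsilon\to0$,
then \eqref{holder} and the interior estimates give a uniformly convergent
subsequence, and its limit is a solution. Here we use that only finitely many
walls come within a given distance of a point. If the suprema were unbounded,
then dividing by them would give a nonzero odd solution for $F=0$. That
contradicts uniqueness.
\end{proof}

\begin{proof}[Proof of Proposition \ref{linear}]
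Let $a$ be a leafwise $(0,1)$-form supported over the annuli $Z$, invariant under
$G^+$ and conjugated by $G\setminus G^+$. Let $g_1$ be its Cauchy transform on
the hyperbolic plane, taken with an invariant kernel cut off at a small fixed
radius. Then $a_1=a-\db g_1$ is smooth along the leaves and is supported over the
$Z^+$. A function $g_2$ with imaginary part $\theta_2$ solves $\db g_2=a_1$ when
\[
 d\Re g_2=2\Re(a_1-i\db\theta_2).
\]
The right side is closed exactly when $\Delta\theta_2$ equals a certain constant
multiple of $*d\Re a_1$. This function is odd. Lemma \ref{poisson} and the
interior Schauder estimates, applied also to differences between leaves, give a
linear solution operator for $\db g=a$ with
\[
 \norm{\Im g}_\rho+\norm{dg}_*\lesssim\norm a_* .
\]

Equation \eqref{lin} reads
$\db g=\mu\,\partial g+\mu\,\partial\log u_0+\mu_YY'+\nu_Y+\nu$. Its coefficients
are $\lesssim\Lambda^{-3/4}$, so a Neumann series gives existence, uniqueness and
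the bound. The $C^\alpha$ bound is the Schauder estimate. If the parameters
converge, then by these estimates a subsequence of the solutions converges at
the regular points to a solution of the limiting equation. Uniqueness gives the
continuity.
\end{proof}

\section{Transverse measures}\label{sec:meas}

Consider $G$-invariant collections $m=(m_a)$ of positive measures on the circles
$\Sigma_a$. Write $\abs{m_a}$ for the mass of $m_a$, and $\abs m$ for the sum of
the masses over the chosen blocks. Let $\sM$ be the set of $m$ with $\abs m=1$
such that
\begin{equation}\label{cone}
 m_a(I)\leq\Lambda_0^2\abs I^{1/4}\abs{m_a}
\end{equation}
for all arcs $I\subset\Sigma_a$. Here $\abs I$ is the fraction of the circle that
$I$ occupies. The set $\sM$ is convex, weakly compact and independent of
$\Lambda$. Its elements have no atoms, so they are carried by regular points.

A leaf of $M_i$ whose ideal point lies in a gap is simply connected. It meets the
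circles $\Sigma_a$ of the leaving blocks in exactly one point. Normalize the
solution $u$ of Proposition \ref{linear} by $\abs u=\delta$ at that point, in the
frame $e$, and transport the $m_a$ along these leaves. We obtain an $L$-valued
measure $u\,dm_i$ on the fibers of $M_i$. For a block $b$ entering $M_i$, let
\[
 (\mathcal Tm)_b=\delta^{-1}\abs u\,dm_i\qquad\text{on }\Sigma_b .
\]
Thus $\mathcal Tm=m$ says that the measures $u\,dm_i$ and $u\,dm_j$ of adjacent
components agree on every block.

\begin{prop}\label{measure}
The formula $\mathcal Tm/\abs{\mathcal Tm}$ defines a continuous map
$\sI\times\sK\times\sM\to\sM$. If $m\in\sM$ and $\mathcal Tm=\lambda m$, then the
following hold.
\begin{enumerate}[(i)]
\item $\lambda\approx(\Lambda_0/\Lambda)^{7/4}$, with constants independent of
$A$.
\item Each $m_a$ has full support, and $\abs{m_a}\geq\Lambda^{-C}$.
\item At a node, the masses within one family agree up to a factor $1+o(1)$. The
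ratio between the two families is $\approx\Lambda_0^{7/4}$. Which family is
heavier is determined by the direction of the edge.
\end{enumerate}
\end{prop}

\begin{proof}
Let $b$ enter $M_i$. Consider a geodesic arc in $S_i$, of length $W$, that starts
on the boundary component of $b$ and is perpendicular to $\partial S_i$ at both
ends. It determines a leaving block $a$, and a holonomy map from the universal
cover $\R$ of $\Sigma_a$ onto an arc of $\Sigma_b$. The arcs so obtained are
disjoint; they correspond to the gaps. The derivative $l$ of the holonomy is the
quotient of the Poisson kernels at the two corresponding points. If $t$ is
measured from the foot of the perpendicular, then
\[
 l\asymp e^{-W-\abs t}=O(\Lambda^{-2}),
\]
and the two points are $\abs{\log l}+O(1)$ apart. On a period of $t$, the
function $l$ varies by a factor $1+O(\ell)$. Write $\kappa_a$ and $\kappa_b$ for
$\kappa_i$ at the two nodes. By the definition of $u_0$ and Proposition
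\ref{linear},
\begin{equation}\label{weight}
 \delta^{-1}\abs u=\frac{\kappa_b}{\kappa_a}\,l^{\,p+O(\Lambda^{-1/2})}
 \qquad\text{on }\Sigma_b .
\end{equation}

The number of perpendiculars with $W\leq2\log\Lambda+r$ is $O(e^r)$. To see this,
pass to the annular cover associated with the starting geodesic. Each
perpendicular ends in its own lift of a half collar, which contains a disc of
fixed radius near the point of entry. These discs are disjoint. They lie within
$\log\Lambda+r+O(1)$ of a geodesic of length $\ell$, hence in a region of area
$O(e^r)$.

Conversely, apply Lemma \ref{reach} to a leaf through $\Sigma_a$. It shows that
every pair $(b,a)$ arises from a perpendicular with
$W\leq2\log\Lambda+O(\log\log\Lambda)$. Since $p>1$, summing over the
perpendiculars of the pair gives
\[
 T_{ba}:=\ell^{-1}\sum\int_\R l^p\,dt\approx\Lambda^{1-2p}=\Lambda^{-7/4}.
\]
The same count controls the error in the exponent of \eqref{weight}, and we get
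\begin{equation}\label{matrix}
 \abs{(\mathcal Tm)_b}=\sum_{a\text{ leaving }M_i}\bigl(1+O(\Lambda^{-1/3})\bigr)
 \frac{\kappa_b}{\kappa_a}\,T_{ba}\abs{m_a}.
\end{equation}

We check \eqref{cone} for the contribution of each $a$ separately. One period is
mapped onto an arc of relative length $\asymp l$. Its share of the contribution
is $\lesssim\Lambda^{2p-1}l^{\,p-C\Lambda^{-1/2}}\lesssim\Lambda l$. So the
periods mapped into an arc $I$ have total share $\lesssim\Lambda\abs I$. At most
two others have images that meet $I$, and the part of each inside $I$ has share
\[
 \lesssim\Lambda l\,\Lambda_0^2(\abs I/l)^{1/4}
 \lesssim\Lambda^{-1/2}\Lambda_0^2\abs I^{1/4}.
\]
Thus \eqref{cone} is preserved. Continuity follows because the series converges
uniformly, the weights are continuous at regular points, and the measures have no
atoms.

Now suppose $\mathcal Tm=\lambda m$. Put $\lambda'=\lambda\Lambda^{7/4}$, and let
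$\Phi_i$ be the sum of $\abs{m_a}/\kappa_a$ over the blocks leaving $M_i$. By
\eqref{matrix},
\[
 \lambda'\abs{m_b}\approx\kappa_b\Phi_i\quad(b\text{ entering }M_i),\qquad
 \lambda'\Phi_j\approx\sum_{i\text{ adjacent to }j}
 \frac{\kappa_i}{\kappa_j}\Phi_i .
\]
Every vertex has an incoming edge. Choosing $j$ with $\Phi_j$ maximal, and then
minimal, we get $\lambda'\approx\Lambda_0^{7/4}$ from \eqref{kappa}. This is (i).
The constant $A$ has played no role in these bounds. It also follows that
$\Phi_i\lesssim\Phi_j$ for each edge from $i$ to $j$. By strong connectivity all
the $\Phi_i$ are comparable in the sense of $\approx$. This gives the lower bound
in (ii) and the comparison of the two families in (iii).

Let $R$ be the largest ratio of two masses within one family. The deck group of
$M_i$ over the unit tangent bundle permutes each family cyclically and preserves
$T_{ba}$. So the $8\times8$ matrix $(T_{ba})$ between two families has constant
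row sums, and its entries are comparable up to $(\log\Lambda)^C$. Hence
\eqref{matrix} gives $R\lesssim1$ and
\[
 R\leq\bigl(1+O(\Lambda^{-1/3})\bigr)\bigl(R-(\log\Lambda)^{-C}(R-1)\bigr).
\]
Therefore $R=1+o(1)$.

Finally, an open arc of $\Sigma_b$ either contains the whole image of a period,
or lies in a single gap. In the second case it is the image of an interval at
least $\Lambda^2/C$ times as long. After finitely many such steps we reach the
first case, so the arc has positive measure.
\end{proof}

\section{Integration along the fibers}\label{sec:int}

Throughout this section we assume $\mathcal Tm=\lambda m$. We construct a new
element of $\sK$ by integrating the measures $u\,dm_i$. At a given node, $i$
denotes the line and $j$ the conic.

The reflection $r$ in the line acts by $-1$ on $L$, and it moves each point of
$M_i$ halfway around its fiber. So $u\,dm_i$ has a unique primitive along the
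fibers that changes sign under $r$, namely
\[
 f_i(q)=-\frac12\int_q^{rq}u\,dm_i .
\]
It is holomorphic along the leaves outside the annuli $Z$.

We compare $f_i$ with an explicit function $F$. Let
\[
 \Theta(z)=\int_0^z\cosh(z'/2)^{-2p}\,dz',\qquad B=\Theta(+\infty).
\]
On a block $a$ of the heavier family put $F=n_a(\Theta(z)+iB\cot\pi p)$. Since
\[
 1+i\cot\pi p=e^{-2\pi ip}(-1+i\cot\pi p),
\]
the final value on one heavy block is the initial value on the next. We let $F$
take this constant value on the light block between them.

\begin{lemma}\label{limit}
The function $F$ is bounded away from zero over $Z^+$. At each node there is a
number $R$, with $\delta\Lambda^{-C}\leq R\leq\delta\Lambda^C$, such that the
following hold uniformly. The integral of $u\,dm_i$ over an arc of a fiber, in a
block over $Z^+$, is $R$ times the increment of $F$, up to $o(R)$. Over the end
of $Z^+$ on the line, $f_i=RF+o(R)$.
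\end{lemma}

\begin{proof}
The function $\Theta$ is a Schwarz--Christoffel map of the strip
$0<\Im z<\pi$. It sends $\R$ to $(-B,B)$. For $t>0$ we have
\[
 \Theta(t+i\pi)=B+e^{-3\pi i/8}\int_t^\infty\sinh(t'/2)^{-2p}\,dt' ,
\]
and the values for $t<0$ are obtained by reflection in the imaginary axis. Near
$i\pi$, the function $\Theta$ behaves like a multiple of $(z-i\pi)^{-7/4}$. By
the argument principle, the image of the strip is the domain lying above the
segment $[-B,B]$ and bounded by that segment and these two diverging rays. This
domain omits the negative imaginary axis. Since $\cot\pi p>0$, the function $F$
has no zero on the closed blocks over $Z^+$.

On a block, $m_i$ is a measure in $t$ of period $\ell$. By Proposition
\ref{linear}, $u$ is a fixed multiple of \eqref{uzero}, times
$\exp O(\Lambda^{-1/2}(1+\abs{\Re z}))$. So the integrals in question are Riemann
sums for increments of $\Theta$, multiplied by the mass of one period over
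$\ell$. By Proposition \ref{measure}, these masses are asymptotically equal on
the heavy blocks and negligible on the light ones. The factor $\lambda$ on the
entering blocks does not affect this. The last assertion follows because $F$ also
changes sign under $r$.
\end{proof}

On a conic there is no such reflection. The integral
\[
 D=\oint u\,dm_j
\]
over the fibers is an invariant holomorphic section of $L$ outside the annuli
$Z$. We do not yet know that it vanishes. Let $d\psi$ be the angular measure on
the fibers, with total mass one. Take the primitive of $u\,dm_j-D\,d\psi$ that
has mean zero on each fiber. It is smooth along the leaves. Average its leafwise
$\db$ over each fiber, cut the result off inside $Z^+\setminus Z$, and subtract
the section given by Lemma \ref{rigid}. Call the resulting function $f_j$.

If $D=0$, then the leafwise $\db$ of the primitive is constant on fibers, so
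$f_j$ is holomorphic along the leaves outside the $Z^+$. In any case $f_j$ is
equivariant. Both $f_i$ and $f_j$ are $O(\delta\Lambda^C)$ over the ends of
$Z^+$, with their leafwise derivatives, because every point of $S_i$ or $S_j$ is
within $O(\log\Lambda)$ of the boundary.

Number the seams at a node cyclically by $k$, and let block $k$ lie between the
seams $k$ and $k+1$. Write $f_{i,k}$ and $f_{j,k}$ for the values on seam $k$ at
the two ends of $Z^+$. Then
\begin{equation}\label{increments}
 f_{i,k+1}-f_{i,k}=\int_k^{k+1}u\,dm_i,\qquad
 f_{j,k+1}-f_{j,k}=\int_k^{k+1}u\,dm_j-b_kD,
\end{equation}
where the $b_k$ are positive constants with sum one.

It remains to find the constants of integration over $Z^+$, that is, the values
on the seams. In the next two lemmas, norms are taken in the flat metric
$\abs{d\xi}$, and they are $C^{1,\alpha}$ norms unless marked otherwise. The
\emph{data} of a function on $Z^+$ are the terms $x^l$, $l\geq0$, of its Fourier
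series at the end on the line, and the terms $y^l$, $l>0$, at the end on the
conic.

\begin{lemma}\label{annulus}
Suppose given data of norm at most $\delta\Lambda^C$, with constant term
$\zeta_0=i\delta n_ae^{Y_0}$, where $Y_0=O(\log\Lambda)$. Then \eqref{curve} has a
solution $\zeta$ on $Z^+$ with these data, with $Y$ near $Y_0$, and with
$\norm{\zeta/\zeta_0-1}=O(\delta^{c/8})$ on $Z$. Any two solutions on this branch
of $Y$ that satisfy
\begin{equation}\label{class}
 \abs{\zeta/\zeta_0-1}\leq\tfrac12,\qquad
 \norm{\partial\zeta/\zeta_0}_{C^\alpha}\leq\Lambda^{-1/2}\qquad\text{on }Z
\end{equation}
differ in norm on $Z^+$ by at most $C$ times the difference of their data.
\end{lemma}

\begin{proof}
Write $\zeta=\zeta_1+Pa$. Here $\zeta_1$ is holomorphic with the given data,
$a=\db\zeta$ is supported in $Z$, and $P$ is the Cauchy transform in the
$x$-plane. The data of $Pa$ vanish. In the coordinate $\xi$ the kernel of $P$ is
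a multiple of $(e^{\xi-\xi'}-1)^{-1}$. It is bounded at infinity, and its
derivative decays exponentially. Hence
\[
 \norm{\partial Pa}_{C^\alpha}\leq C\norm a_{C^\alpha},\qquad
 \norm{Pa}_{C^\alpha}\leq C\Lambda\norm a_{C^\alpha}.
\]
For two functions satisfying \eqref{class}, the right sides of \eqref{curve}
differ in $C^\alpha$ by at most
\[
 C\Lambda^{-2/3}\norm{\partial(\zeta-\zeta')}_{C^\alpha}
 +C\Lambda^{-3/2}\norm{\zeta-\zeta'}_{C^\alpha},
\]
with norms on $Z$. So \eqref{curve} is a contraction equation for $a$. On $Z$, the
nonconstant part of $\zeta_1$ is smaller than its data by a factor
$O(\delta^{c/2})$. This gives the existence and the first estimate. For two
solutions it also bounds $\norm{a-a'}_{C^\alpha}$ by $C\Lambda^{-3/2}$ times the
difference of the data, and the last assertion follows.
\end{proof}

\begin{lemma}\label{polar}
An invariant holomorphic section of $L$ over a conic minus the discs
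$\abs y<\delta^{c/2}$ is determined by its principal parts, and any invariant
collection of principal parts occurs. On the boundary circles, the remaining
terms of the Laurent series have norm at most $C\delta^{c/2}$ times the largest
norm of the principal parts.
\end{lemma}

\begin{proof}
Cut the principal parts off at a fixed radius, where they are smaller by a factor
$O(\delta^{c/2})$. Then correct the result by Lemma \ref{rigid}. The estimates are
uniform by Proposition \ref{config}(ii) and Lemma \ref{thick}.
\end{proof}

Given such a section $\varsigma$ on each conic, chosen $G$-equivariantly, let
$\zeta_k$ be the solution from Lemma \ref{annulus} that has the data of $f_{i,k}$
and $f_{j,k}+\varsigma$. The lemma applies by Lemma \ref{limit}. We require that
at every node
\begin{equation}\label{centre}
 \varsigma\quad\text{and}\quad\frac1{16}\sum_k(\zeta_k-f_{j,k})
 \quad\text{have the same principal part.}
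\end{equation}
Only the positive terms of $\varsigma$ enter the data. So by the two lemmas,
\eqref{centre} is a contraction equation on a ball of radius $\delta\Lambda^C$,
and it determines $\varsigma$. The solution $\zeta_k$ can be computed in either
block adjacent to seam $k$. By uniqueness, the two results correspond under
\eqref{twist}.

On block $k$ over $Z^+$ we now define
\begin{equation}\label{output}
 \zeta=\zeta_k+\int_k u\,dm_i ,
\end{equation}
where the integral runs along the fiber from seam $k$. By Lemmas \ref{limit} and
\ref{annulus}, $\zeta=RF+o(R)$ over $Z$. The function $F/n_a$ does not depend on
$\arg x$ in the coordinates used for $\sK$. Fixing a branch of its logarithm once
and for all therefore determines
\[
 \tilde Y=\log(\zeta/i\delta n_a).
\]
These are also the branches that we use in Lemma \ref{annulus}.

\begin{prop}\label{selfmap}
The pair $(\tilde Y,\partial\tilde Y)$ lies in $\sK$. It depends continuously on
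$(\Lambda,Y,Y',m)$, on the set where $m$ is an eigenvector of $\mathcal T$.
\end{prop}

\begin{proof}
We have $\abs{\tilde Y}=O(\log\Lambda)$. Along the leaves, $\zeta/R$ is bounded in
$C^{1,\alpha}$ for the hyperbolic metric, by Proposition \ref{linear} and Lemma
\ref{annulus}. For the fiber direction, normalize the periodic measure on a block
to have mass $\ell$ per period. An interval of length $r\leq1$ has mass at most
$r+\ell$. If $r\leq\ell$, its mass is also $\lesssim\Lambda^{5/4}r^{1/4}$, by
\eqref{cone}. So in all cases its mass is $\lesssim r^{1/9}$.

Now $\abs u$ and $\abs{\partial u}$ are $O(\delta e^{-\abs{\Re z}})$, while the
angular measure is $\asymp e^{-\abs{\Re z}}dt$. Hence $\zeta/R$ and
$\partial\zeta/R$ vary by $\lesssim\vartheta^{1/9}$ on an arc of angle
$\vartheta$. The $C^\alpha$ norms of $\tilde Y$ and $\partial\tilde Y$ are
therefore $\lesssim1$, which is less than $\Lambda_0^{1/4}$. The integrals depend
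continuously on the parameters, as in Proposition \ref{measure}, and so do the
fixed points of the contractions. The H\"older bounds make the convergence
uniform.
\end{proof}

\section{The Levi-flat immersion}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{measure}(i) we can choose $A$ so that every eigenvector in
$\sM$ has $\lambda>1$ at the left endpoint of $\sI$, and $\lambda<1$ at the right
endpoint. Then fix $s$ small enough for all the preceding estimates.

The points of $\sI\times\sK\times\sM$ at which $m$ is an eigenvector form a closed
set. By Dugundji's theorem \cite{Dug}, a continuous map from a closed subset of a
metric space to a convex subset of a Banach space extends to the whole space,
with values in the same convex set. So we can extend the map of Proposition
\ref{selfmap} to all of $\sI\times\sK\times\sM$. We also send $m$ to
$\mathcal Tm/\abs{\mathcal Tm}$, and $\Lambda$ to the point of $\sI$ nearest to
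$\Lambda+\abs{\mathcal Tm}-1$. By the Schauder--Tychonoff theorem the resulting
map has a fixed point. There $m$ is an eigenvector, and the choice of $A$ forces
$\lambda=1$. Thus
\[
 \mathcal Tm=m,\qquad Y=\tilde Y,\qquad Y'=\partial Y .
\]

We first check that \eqref{output} solves \eqref{curve} on every plaque. Along a
fiber, $\zeta$, $\partial\zeta$ and $\db\zeta$ are continuous functions of bounded
variation. Their differentials are $u\,dm_i$, $\partial u\,dm_i$ and
$\db u\,dm_i$. By the chain rule and \eqref{lin}, the expression
$\db\zeta-\mu\,\partial\zeta-\nu\zeta$ is constant along the fiber in each block.
It vanishes on the initial seam, so it vanishes everywhere.

Next we show that the pieces fit together. Let $\zeta_k^+$ be the value of
\eqref{output} on the final seam of block $k$. It solves \eqref{curve}. It also
satisfies \eqref{class} with the constant term of $\zeta_{k+1}$, by Lemma
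\ref{limit} and the leafwise bound in the proof of Proposition \ref{selfmap}. Since
$u\,dm_i=u\,dm_j$ on the blocks, \eqref{increments} shows that the data of
$\zeta_k^+-\zeta_{k+1}$ consist of the positive terms of $b_kD$ alone. At the end
of $Z^+$ on the conic we have
\[
 \sum_k(\zeta_k^+-\zeta_{k+1})=\sum_k(\zeta_k^+-\zeta_k)=D .
\]
Let $\norm D$ be the largest norm of $D$ on the boundary circles of the conic.
Lemmas \ref{annulus} and \ref{polar} give $\norm D\leq C\delta^{c/2}\norm D$.
Therefore $D=0$, and $\zeta_k^+=\zeta_{k+1}$.

It follows from \eqref{increments} that $\zeta_k-f_{i,k}$ is independent of $k$.
The reflection in the line fixes $x$, permutes the seams and changes the sign of
this function. So it is zero. Likewise $\zeta_k-f_{j,k}-\varsigma$ is independent
of $k$. Its positive terms vanish by the choice of the data, and its principal
part vanishes by \eqref{centre}. Its constant term vanishes because the stabilizer
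of the node acts nontrivially on $L$.

Now glue adjacent closed blocks over $Z^+$ along their seams by \eqref{twist}.
Near the two ends of $Z^+$ this is the gluing already present in $M_i$ and $M_j$.
We obtain a closed foliated topological three-manifold $M$. The maps
$\Psi_i\circ f_i$, $\Psi_j\circ(f_j+\varsigma)$ and $\Psi_a\circ\zeta$ define a
continuous map $M\to\CP^2$; over $Z^+\setminus Z$ we apply the tubular maps to
$\zeta$. It sends leaves to complex curves. Across $\partial Z^+$ this follows
from Morera's theorem.

It remains to prove regularity. From now on constants may depend on $s$. In a
foliation chart the map is a smooth local diffeomorphism $\Psi$, composed with a
family of graphs $(w,f(w,\cdot))$ for which $df=u\,dm$. Normalize $u$ to have
modulus one on a transversal. The measure has full support and no atoms, so its
distribution function $t$ is a transverse coordinate. Then
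\begin{equation}\label{final}
 f(w,t)=f(w,0)+\int_0^tu(w,t')\,dt' .
\end{equation}
Since $u\neq0$, it suffices to show that $u$ is H\"older continuous in $t$, with
values in $C^{1,\beta}$.

By Proposition \ref{linear}, $u$ has one-sided limits $u^\pm$ along a leaf that
contains a seam. Such a leaf is an annulus with one closed geodesic. Both limits
solve the linearized equation along the same complex curve, so they are
holomorphic sections of its normal bundle. On a seam, the change \eqref{twist}
multiplies $u_0$ by a positive function. Hence
$\theta^+-\theta^-=\arg(u^+/u^-)$, and this function is harmonic on the annulus.
By Proposition \ref{linear} it is $O(e^{-\beta d})$, where $d$ is the distance to
the closed geodesic. By the maximum principle it vanishes. So $u^+=u^-$ after
normalization.

Consider an arc of a fiber, of small angle $\vartheta$. At most one wall with an
endpoint in this arc comes within distance $\frac12\log(1/\vartheta)$, because two
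such walls would pass within a bounded distance of each other. Split the arc at
that endpoint. On each part $\rho=O(\vartheta^{1/2})$, and $u$ does not jump
between the parts. Thus $u$ is H\"older continuous as a function of the angle.

Finally, follow the geodesic ray from the midpoint of the arc for time
$\log(1/\vartheta)$. For the same reason as before, it crosses at most one wall
with an endpoint in the arc. So the holonomy along the ray takes at least half of
the arc to an arc of angle $\asymp1$ in another fiber. Such arcs have measure
bounded below, by full support and compactness. Along the ray, $\abs u$ changes by
a factor at most $\vartheta^{-C}$. Hence the original arc has measure at least
$\vartheta^C/C$. The angle is therefore a H\"older function of $t$, and
\eqref{final} defines an immersion of class $C^{1,\gamma}$ for some $\gamma>0$.
\end{proof}

\section{The configuration of lines and conics}\label{sec:ex}

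\begin{proof}[Proof of Proposition \ref{config}]
We use three curves, each with marked points and a finite group.

The first is the conic $C=\{Q=0\}$, marked at the $18$ zeros of $J$, with the
group of signed permutations. In $PGL_3(\C)$ this is the rotation group of the
cube. The marked points form two orbits. One is the orbit of
$q_0=[1:1:i\sqrt2]$, whose stabilizer is generated by the transposition $r$ of
$z_1$ and $z_2$. The other is the orbit of $q_\pm=[1:\pm i:0]$, whose stabilizer
is generated by $r'(z)=(-z_2,z_1,z_3)$.

The second is the line $B'=\{z_3=0\}$, marked at the zeros of
$z_1^{10}+z_2^{10}$. Its group is generated by $r'$ and
$\operatorname{diag}(e^{2\pi i/5},e^{-2\pi i/5},1)$. The marked points form the
two orbits of $q_+$ and $q_-$, and both points have stabilizer
$\langle r'\rangle$. The square of $r'$ is the reflection in $B'$.

The third is the line $B=\{z_1=z_2\}$, with the group $\langle r\rangle$. In the
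coordinate $t=z_3/z_1$ it is marked at the points $t_k=\sqrt2e^{i\varphi_k}$,
where $\varphi_k=ks$ for $1\leq k\leq5$, and
\[
 (\varphi_6,\dots,\varphi_{10})=
 \bigl(\tfrac\pi4-s,\ \tfrac\pi2-3s,\ \tfrac{3\pi}4-5s,\
 \tfrac{5\pi}4-2s,\ \tfrac{3\pi}2-4s\bigr).
\]
We pair these points by $(k,k')=(1,6),(3,7),(5,8),(2,9),(4,10)$.

Form a chain by attaching one copy of $C$ to $B'$ at $q_+$ and another at $q_-$.
Its two free ends are the points $q_0$ of the two conics. For each $k\leq5$,
translate the chain and its groups by $\operatorname{diag}(1,1,t_k/(i\sqrt2))$.
Both ends then lie at $t_k\in B$. Let $h_k$ be complex conjugation followed by the
map $\operatorname{diag}(1,1,\cdot)$ for which $h_k(t_{k'})=t_k$. It preserves $B$
and commutes with $r$.

Let $G$ be generated by the groups of these sixteen curves and by the $h_k$. It is
finite, because all the matrices are monomial with entries that are roots of
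unity. For each of the sixteen curves take one translate for each coset of its
group in $G$. Attach the first end of chain $k$ to $B$ at $t_k$. Attach its second
end to the copy $h_kB$ at $h_k(t_{k'})$. Extend these attachments, and those inside
the chains, by $G$.

At each attachment the stabilizers on the two sides coincide. So every marked
point is used exactly once, and we obtain a nodal curve $\Gamma$. It is connected
by the choice of generators of $G$, and its branches are transverse. The stabilizer
of a node acts on $L$ by its Jacobian determinant. This is $-1$ for $r$ at $q_0$,
and a primitive fourth root of unity for $r'$ at $q_\pm$. Properties (i), (ii) and
(iii) follow. The quotient of the dual graph by $G$ consists of five cycles of
length four through the vertex $B$.

For (iv) we construct the inverse sections $\sigma_i^{-1}$. Let $\Xi$ be the
contraction of $dz_1\wedge dz_2\wedge dz_3$ with the Euler field. On $C$ and on
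$B'$ take
\[
 \bigl(\operatorname{Res}(\Xi/R)\bigr)^3\otimes\Xi^8,\qquad
 R=QJ\ \text{ and }\ R=z_3(z_1^{10}+z_2^{10})\ \text{ respectively}.
\]
As $\deg R=11$, this expression is homogeneous of degree zero. It is a nowhere
zero section of $\omega^3\otimes K^8$. It is invariant, because each of the two
groups is generated by matrices of determinant one that preserve $R$.

On $B$ let $P(t)=\prod(t-t_k)$ and
$\Omega=d\log(z_2/z_1)\wedge d\log(z_3/z_1)$, and take
\[
 (dt/P)^3\otimes(t\Omega)^8 .
\]
Along $B$, the form $\Omega$ has a simple pole at $t=0$ and a double pole at
$t=\infty$. So this section is also nowhere zero, and it is invariant under $r$.
Trivialize $\omega$ at the nodes by the residue and $K$ by $\Omega$. The value at
$t_k$ is then $v_k=t_k^8P'(t_k)^{-3}$. From
\[
 t_k-t_l=2\sqrt2\,i\,e^{i(\varphi_k+\varphi_l)/2}
 \sin\tfrac{\varphi_k-\varphi_l}2
\]
we find that $\arg v_k\equiv-4\varphi_k+\pi k+\text{const}\pmod{2\pi}$. For each
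of our five pairs, $-4(\varphi_k+\varphi_{k'})+\pi(k+k')$ is a multiple of $2\pi$.
Hence $\arg(v_kv_{k'})$ is the same for all of them. Moreover
$\abs{v_k}\asymp s^{-12}$ and $\abs{v_{k'}}\asymp1$.

Scale the sections on chain $k$ so that they match at its first three nodes. The
chains are translates of one another by maps that preserve $\Omega$. So the value
at the last end is $c_0v_k$, with $c_0$ independent of $k$. The section
transported to $h_kB$ has the value $\bar v_{k'}$ there. The five quotients
$c_0v_k/\bar v_{k'}$ have the same argument. Multiplying the section on $B$ by a
constant of modulus one makes them all positive, and they are $\asymp s^{-12}$.

Finally, multiply the sections in each chain by positive constants, so as to
spread this quotient evenly over the four nodes of the cycle. Each of the five
cycles is then a directed cycle through $B$. This proves (iv).
\end{proof}

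\begin{thebibliography}{Mon11}

\bibitem[AR23]{AR}
M.~Alkateeb and J.~Rebelo, \emph{Examples of harmonic foliated currents and
singular Levi-flats on the projective plane}, arXiv:2304.03744.

\bibitem[BL98]{BL}
M.~Babillot and F.~Ledrappier, \emph{Geodesic paths and horocycle flow on abelian
covers}, Lie groups and ergodic theory (Mumbai, 1996), Narosa, New Delhi, 1998,
1--32.

\bibitem[CS07]{CS}
J.~Cao and M.-C.~Shaw, \emph{The $\bar\partial$-Cauchy problem and nonexistence of
Lipschitz Levi-flat hypersurfaces in $\mathbb{C}P^n$ with $n\geq3$}, Math. Z.
\textbf{256} (2007), 175--192.

\bibitem[Der05]{Der}
B.~Deroin, \emph{Hypersurfaces Levi-plates immerg\'ees dans les surfaces complexes
de courbure positive}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{38} (2005), 57--75.

\bibitem[DK07]{DK}
B.~Deroin and V.~Kleptsyn, \emph{Random conformal dynamical systems}, Geom. Funct.
Anal. \textbf{17} (2007), 1043--1105.

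\bibitem[DO85]{DO}
K.~Diederich and T.~Ohsawa, \emph{Harmonic mappings and disc bundles over compact
K\"ahler manifolds}, Publ. Res. Inst. Math. Sci. \textbf{21} (1985), 819--833.

\bibitem[Dug51]{Dug}
J.~Dugundji, \emph{An extension of Tietze's theorem}, Pacific J. Math. \textbf{1}
(1951), 353--367.

\bibitem[HT80]{HT}
M.~Handel and W.~P.~Thurston, \emph{Anosov flows on new three manifolds}, Invent.
Math. \textbf{59} (1980), 95--103.

\bibitem[Leb07]{lebl:nm}
J.~Lebl, \emph{Nowhere minimal CR submanifolds and Levi-flat hypersurfaces},
J. Geom. Anal. \textbf{17} (2007), 321--341.

\bibitem[Leb12]{lebl:alg}
J.~Lebl, \emph{Algebraic Levi-flat hypervarieties in complex projective space},
J. Geom. Anal. \textbf{22} (2012), 410--432.

\bibitem[LN99]{LN}
A.~Lins Neto, \emph{A note on projective Levi flats and minimal sets of algebraic
foliations}, Ann. Inst. Fourier (Grenoble) \textbf{49} (1999), 1369--1385.

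\bibitem[Mon11]{Mon}
G.~Mondello, \emph{Riemann surfaces with boundary and natural triangulations of
the Teichm\"uller space}, J. Eur. Math. Soc. \textbf{13} (2011), 635--684.

\bibitem[Pat76]{Pat}
S.~J.~Patterson, \emph{The limit set of a Fuchsian group}, Acta Math. \textbf{136}
(1976), 241--273.

\bibitem[Sha25]{Sh}
R.~Shafikov, \emph{Levi-flats in $\mathbb{CP}^n$: a survey for nonexperts},
J. Geom. Anal. \textbf{35} (2025), article 181.

\bibitem[Siu00]{Siu}
Y.-T.~Siu, \emph{Nonexistence of smooth Levi-flat hypersurfaces in complex
projective spaces of dimension $\geq3$}, Ann. of Math. (2) \textbf{151} (2000),
1217--1243.

\bibitem[Sul79]{Sul}
D.~Sullivan, \emph{The density at infinity of a discrete group of hyperbolic
motions}, Inst. Hautes \'Etudes Sci. Publ. Math. \textbf{50} (1979), 171--202.

\end{thebibliography}

\end{document}
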